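\documentclass[11pt]{amsart}
\usepackage{amssymb,latexsym,amsmath}
\numberwithin{equation}{section}
\newtheorem{definition}[equation]{Definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}

\def\bC{\mathbb{C}}
\def\bO{\mathbb{O}}
\def\bP{\mathbb{P}}
\def\bQ{\mathbb{Q}}
\def\bZ{\mathbb{Z}}
\def\cE{\mathcal{E}}
\def\cF{\mathcal{F}}
\def\cH{\mathcal{H}}
\def\cL{\mathcal{L}}
\def\cN{\mathcal{N}}
\def\cO{\mathcal{O}}
\def\cS{\mathcal{S}}
\def\cT{\mathcal{T}}
\def\cU{\mathcal{U}}
\def\d{\delta}
\def\s{\sigma}
\def\e{\varepsilon}
\def\II{\mathit{II}}
\def\tch{\operatorname{ch}}
\def\trank{\operatorname{rank}}
\def\tim{\operatorname{im}}
\def\tcoker{\operatorname{coker}}
\def\tSeg{\mathit{Seg}}
\def\op{\oplus}
\def\ot{\otimes}

\begin{document}
\title{Secant defects, linear normality and $K$-theory}
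\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the secant defect of a smooth projective variety of dimension $n$ is at most $2\log_2 n+2$, unless the secant variety fills the ambient space. Zak's theorem on linear normality gives the bound $n/2$. It follows that a smooth nondegenerate variety of codimension $a\ge 2$ and dimension greater than $a+2\log_2(a-1)+1$ is linearly normal.

For manifolds with locally quadratic entry locus, other than quadrics, we prove that the secant defect is at most eight. The Cayley plane attains this bound.

The first theorem is reduced to an integrality statement for vector bundles on the general entry locus. The second is reduced to a Chern class calculation on a one-parameter family of fibers of a second fundamental form.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{History and statement of the problem}

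The rigidity theory of projective varieties recognizes a homogeneous variety from a few derivatives at a general point. Griffiths and Harris \cite{GH} conjectured that $\tSeg(\bP^2\times\bP^2)$ is determined by its second fundamental form. Landsberg \cite{Lrigid} proved this, and Hwang and Yamaguchi \cite{HY} and Landsberg and Robles \cite{LR} extended the theory to Hermitian symmetric spaces and to adjoint varieties. These theorems identify a variety once its differential invariants are known. They leave a complementary question: how degenerate can the second fundamental form of a \emph{smooth} variety be, and are the homogeneous examples the extreme ones? The basic measure of degeneracy is the secant defect.

\begin{definition}
Let $X\subset\bP V$ be an irreducible variety of dimension $n$, contained in no hyperplane. Let $\s(X)$ be the closure of the union of its secant lines.
\begin{itemize}
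\item[$\circ$] The \emph{secant defect} of $X$ is $\d=\d(X)=2n+1-\dim\s(X)$.
\item[$\circ$] We say $X$ is \emph{linearly normal} if $V^*\to H^0(X,\cO(1))$ is surjective.
\item[$\circ$] A smooth $X$ with $\d\ge1$ is an \emph{LQEL manifold} (it has \emph{locally quadratic entry locus}) if two general points of $X$ lie on a $\d$-dimensional quadric contained in $X$.
\end{itemize}
\end{definition}

Suppose that $X$ is smooth and $\s(X)\ne\bP V$. Hartshorne \cite{Har} conjectured, and Zak \cite{Zak} proved, that $\d\le n/2$. Equivalently, a smooth variety of codimension $a$ is linearly normal when $n>2a-2$. Zak also showed that equality holds only for the four Severi varieties $v_2(\bP^2)$, $\tSeg(\bP^2\times\bP^2)$, $G(2,6)$ and $\bO\bP^2=E_6/P_1$. Their defects are $1$, $2$, $4$ and $8$. No example with $\d>8$ is known, and Lazarsfeld and Van de Ven \cite{LV} asked whether there is one. As far as we know, no general bound on $\d$ that is sublinear in $n$ has been proved.

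More is known under additional hypotheses. Landsberg \cite{Lsec} found Clifford modules in the second fundamental forms of a class of varieties with degenerate tangential variety. Russo \cite{Ru} proved that $2^{\lfloor(\d-1)/2\rfloor}$ divides $n-\d$ for an LQEL manifold, and Fu \cite{Fu} obtained a logarithmic bound on $\d$ for LQEL manifolds other than quadrics. Nash \cite{Nash}, following a suggestion of Atiyah and Berndt \cite{AB}, reproved Russo's theorem using the topological $K$-theory of a quadric. For an arbitrary smooth variety there is no quadric to work with: intersecting $\bO\bP^2$ with a hypersurface of large degree gives a variety with $\d=6$ that contains no rational curve through a general point.

\subsection{Results}

\begin{theorem}\label{mainthm}
Let $X^n\subset\bP V$ be a smooth variety with $\s(X)\ne\bP V$ and $\d\ge1$. Then the Gauss map of $\s(X)$ has even rank $2m$, where $1\le m\le n-\d$, and
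$$
2^{\lfloor(\d-1)/2\rfloor}\quad\hbox{divides}\quad m\,.
$$
In particular, $\d\le 2\log_2(n-\d)+2$.
\end{theorem}

\noindent Theorem \ref{mainthm} is proved in \S\ref{entrysect} and \S\ref{Ksect}. It says that the secant variety of a smooth $n$-fold either fills the ambient space or has dimension at least $2n-2\log_2n-1$.

\medskip

\noindent{\it Remark.} The Cayley plane has $m=\d=8$ and gives equality in the last assertion. Zak's bound is better for some small $n$, and Theorem \ref{mainthm} is better for every $n\ge18$. Setting $\d=n/2$ recovers the fact that a Severi variety has dimension at most $16$.

\begin{corollary}\label{lncor}
A smooth nondegenerate variety $X^n\subset\bP^{n+a}$, $a\ge2$, is linearly normal whenever
$$
n \ > \ a+2\log_2(a-1)+1\,.
$$
\end{corollary}

\noindent The leading term cannot be improved: the Grassmannians $G(2,r)$, $r\ge6$, have isomorphic projections with $n=a+3$. In terms of local differential geometry, Theorem \ref{mainthm} says that the second fundamental form $\II:S^2T_xX\to N_xX$ of a smooth variety has nearly maximal rank.

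\begin{corollary}\label{IIcor}
Let $X^n\subset\bP V$ be smooth, and let $x\in X$ and $v\in T_xX$ be general. Then either $\II(v,\cdot):T_xX\to N_xX$ is surjective, or its kernel has dimension at most $2\log_2n+1$.
\end{corollary}

\noindent Cones show that smoothness cannot be dropped. However,

\begin{corollary}\label{singcor}
If the singular locus of $X$ has dimension $b$ and $\s(X)\ne\bP V$, then $\d\le2\log_2n+b+3$.
\end{corollary}

For LQEL manifolds we answer the question of Lazarsfeld and Van de Ven. Here the secant variety is allowed to fill $\bP V$.

\begin{theorem}\label{lqelthm}
An LQEL manifold with $\d\ge7$ is a quadric hypersurface, or else $(n,\d)$ is $(15,7)$ or $(16,8)$.
\end{theorem}

\noindent Theorem \ref{lqelthm} is proved in \S\ref{lqelsect}. Both pairs occur, for $\bO\bP^2$ and its smooth hyperplane section. The two theorems combine as follows.

\begin{corollary}\label{eightcor}
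In Theorem \ref{mainthm}, if $m=n-\d$ then $\d\le8$. If $\d>8$, then $n\ge2^{\lfloor(\d-1)/2\rfloor}+\d+1\ge26$.
\end{corollary}

\noindent The four corollaries are proved in \S\ref{restsect}.

\subsection{Reduction to $K$-theory}

Let $\Sigma$ be the variety of pairs $(x,y)$ whose secant line passes through a general point $p\in\s(X)$. It is smooth of dimension $\d$, and exchanging $x$ and $y$ is an involution $\iota$ of $\Sigma$. The second fundamental form of $\s(X)$ at $p$ produces a vector bundle $\cN$ of rank $m$ on $\Sigma$ and an exact sequence
\begin{equation}\label{introseq}
0\ \to\ \cN\ \to\ \cO_\Sigma^{\,2m}\ \to\ \iota^*\cN(1)\ \to\ 0\,.
\end{equation}
When $\Sigma$ is a quadric this is the sequence satisfied by the spinor bundles, and a relation of this form is the basis of Nash's argument.

In general we know almost nothing about the topology of $\Sigma$, so \eqref{introseq} by itself gives no restriction on $m$. We get around this by letting $p$ vary. The varieties $\Sigma$ are the fibers of a map from a smooth projective variety built out of $X\times X$, the bundle $\cN$ extends to that variety as a coherent sheaf, and the Barth--Larsen theorem applies to $X$. The outcome (Proposition \ref{integralprop}) is:

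\smallskip
\begin{quote}
{\it Below cohomological degree $\d$, a vector bundle defined on the general entry locus has the Chern character of a $K$-theory class on projective space.}
\end{quote}
\smallskip

\noindent Then \eqref{introseq} forces $2m$ to be divisible by $1+\cO(1)$ in a truncation of the $K$-theory of projective space. This is Theorem \ref{mainthm}.

Theorem \ref{lqelthm} needs an obstruction of a different kind, since spinor bundles exist on quadrics of every dimension. We find one by comparing Chern classes over a one-parameter family of fibers, where a single fiber gives no condition.

\subsection{Overview}
In \S\ref{backsect} we state the two classical theorems that we use. In \S\ref{entrysect} we construct the sequence \eqref{introseq}, first for the Grassmannian and then in general. In \S\ref{Ksect} we prove the integrality statement and deduce Theorem \ref{mainthm}. Section \ref{lqelsect} treats LQEL manifolds, and \S\ref{restsect} contains the remaining proofs.

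\subsection{Generalizations}
We do not prove that $\d\le8$ for every smooth variety with $\s(X)\ne\bP V$. The case $m<n-\d$ remains open. The argument of \S\ref{lqelsect} uses the lines on $X$, and in that case there need not be any. We also use characteristic zero, through generic smoothness.

\subsection{Notational conventions}
We work over $\bC$. Varieties $X\subset\bP V$ are closed, irreducible and nondegenerate. We write $\hat X\subset V$ for the affine cone and $\hat T_xX\subset V$ for the affine tangent space. We suppress the twists by lines in the second fundamental form, and set $\II_v=\II(v,\cdot)$. Projectivizations are spaces of lines. For a smooth variety, $K(\cdot)$ is the Grothendieck ring of algebraic vector bundles, which is also the Grothendieck group of coherent sheaves. Cohomology has rational coefficients unless we indicate otherwise.

\section{Secant and tangential varieties}\label{backsect}

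\subsection{The second fundamental form}
Let $X$ be smooth, and let $\tau(X)$ be the union of its embedded tangent spaces. For general $x\in X$ and $v\in T_xX$ one has $\dim\tau(X)=n+\trank\II_v$, see \cite{GH}. By the theorem of Fulton and Hansen \cite{FH}, either $\dim\tau(X)=2n$ and $\d=0$, or $\tau(X)=\s(X)$. Together these give

\begin{proposition}\label{FHprop}
Suppose that $\d\ge1$, or that $\II_v$ is not injective. Then $\tau(X)=\s(X)$ and $\trank\II_v=n+1-\d$.
\end{proposition}

\subsection{The Barth--Larsen theorem}

\begin{theorem}[\cite{Larsen}, see {\cite[\S3.2]{Laz}}]\label{BLthm}
Let $X^n\subset\bP^r$ be smooth. Then $\pi_i(\bP^r,X)=0$ for $i\le2n-r+1$, and $H^i(\bP^r,\bZ)\to H^i(X,\bZ)$ is an isomorphism for $i\le2n-r$.
\end{theorem}

Projection from a linear space disjoint from $\s(X)$ embeds $X$ in $\bP^r$ with $r=\dim\s(X)=2n+1-\d$. Assume $\d\ge1$, and set
$$
s \ = \ \lfloor(\d-1)/2\rfloor\,.
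$$
Let $H$ be the hyperplane class. Since $2s\le\d-1=2n-r$, Theorem \ref{BLthm} has the following consequence.

\begin{lemma}\label{BLlemma}
In degrees at most $2s$, the cohomology of $X$ is spanned by the powers of $H$. There is a continuous map $j:\bP^s\to X$ such that $j^*H$ is the hyperplane class of $\bP^s$.
\end{lemma}

\begin{proof}
The first statement is immediate. For the second, $\bP^s$ is a cell complex of dimension $2s<\d$, so the linear inclusion $\bP^s\subset\bP^r$ is homotopic to a map into $X$.
\end{proof}

\section{The entry loci}\label{entrysect}

In this section and the next, $X$ satisfies the hypotheses of Theorem \ref{mainthm}, and $\s=\s(X)$.

\subsection{The abstract secant variety}\label{abssect}
Let $\cH$ be the blow-up of $X\times X$ along the diagonal, with exceptional divisor $E$ and projections $\pi_1,\pi_2:\cH\to X$. Set $H_i=\pi_i^*H$. The coordinates of $x\wedge y$ generate the ideal of the diagonal. So the secant and tangent lines define a rank two subbundle $\cL\subset V\ot\cO_\cH$, which contains $\cO(-H_1)$ and $\cO(-H_2)$ as subbundles and satisfies
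\begin{equation}\label{detL}
\det\cL \ = \ \cO(E-H_1-H_2)\,.
\end{equation}
The variety $\cS=\bP\cL$ is smooth and projective of dimension $2n+1$, and has a surjective morphism $\mu:\cS\to\s$. We keep the names $E$, $H_i$, $\pi_i$ for their pull-backs to $\cS$. Exchanging the two factors of $X\times X$ gives an involution $\iota$ of $\cS$ with $\mu\circ\iota=\mu$. Its fixed locus is the divisor $E$.

Fix a dense open set $\s^\circ\subset\s\setminus X$ such that $\s^\circ$ is smooth, $\mu$ is smooth over $\s^\circ$, and the Gauss map of $\s$ has constant rank on $\s^\circ$. Put $\cS^\circ=\mu^{-1}(\s^\circ)$. For $p\in\s^\circ$, we call the fiber $\Sigma=\mu^{-1}(p)$ the \emph{entry locus}. It is a smooth projective variety of pure dimension $\d$, possibly disconnected.

\begin{lemma}\label{linelemma}
The line bundles $\cO(H_1)$, $\cO(H_2)$ and $\cO(E)$ have isomorphic restrictions to $\Sigma$, and this restriction is ample.
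\end{lemma}

\begin{proof}
On $\Sigma$ the bundle $\cL$ contains the constant line $\hat p$. Since $p\notin X$, this line is everywhere distinct from $\cO(-H_i)$. Therefore $\cL|_\Sigma\simeq\cO\op\cO(-H_i)$ for $i=1,2$. Take determinants and compare with \eqref{detL}.

The line through $p$ and a point $x\in X$ meets $X$ in a finite set. So $\pi_1:\Sigma\to X$ is finite, and $H_1$ is ample on $\Sigma$.
\end{proof}

\noindent We denote the first Chern class of this line bundle by $h\in H^2(\Sigma)$. Note that $\iota^*h=h$.

\subsection{Terracini's lemma}
For $p\in\s^\circ$, let $L_p=\hat T_p\s$. Let $Q_p:S^2L_p\to V/L_p$ be the second fundamental form of the cone $\hat\s$, and set
$$
\Pi_p \ = \ \{u\in L_p \mid Q_p(u,\cdot)=0\}\,,\qquad M_p \ = \ L_p/\Pi_p\,.
$$
These are the fibers of vector bundles $L$, $\Pi$, $M$ on $\s^\circ$, which we pull back to $\cS^\circ$. They are trivial on each entry locus. The rank of $M$ is the rank of the Gauss map of $\s$. It is positive, because $\s$ is nondegenerate and different from $\bP V$, and hence is not linear.

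Let $\cT_i\subset V\ot\cO$ be the pull-back by $\pi_i$ of the bundle of affine tangent spaces of $X$. The map $\cT_2\to V/\cT_1$ vanishes along $E$, so it extends to a map $\cT_2(E)\to V/\cT_1$. We need a form of Terracini's lemma that holds along $E$ as well.

\begin{lemma}\label{terracini}
On $\cS^\circ$ we have $\cT_1,\cT_2\subset L$, and $\cT_2(E)\to L/\cT_1$ is a surjection of vector bundles.
\end{lemma}

\begin{proof}
Since $\mu$ is smooth on $\cS^\circ$, the space $L$ is at every point the image of the differential of the map to $V$ from the cone over $\cS$. Away from $E$ this map is $(x,y)\mapsto x+y$, with $x,y\in\hat X$ both nonzero because $p\notin X$. Thus $L=\cT_1+\cT_2$ there.

Near a point of $E$, let $f:\bC^n\supset U\to V$ be a lift of a local parametrization of $X$. Coordinates on $\cH$ are $(x,\e,v)$, where $y=x+\e v$ and $v$ ranges over an affine hyperplane of $\bC^n$ not through the origin. The map from the cone over $\cS$ is
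$$
(\alpha,\beta,x,\e,v)\ \mapsto\ \alpha\,f(x)\ +\ \beta\ \frac{f(x+\e v)-f(x)}{\e}\,,
$$
and $\beta\ne0$ because $p\notin X$. At $\e=0$ its partial derivatives span the same space as $f$, the $\partial_if$ and the $\partial_v\partial_if$. On the other hand, $\cT_2(E)$ has the frame $f(y)/\e$, $\partial_if(y)/\e$. Modulo $\cT_1$, these vectors take the values $0$ and $\partial_v\partial_if$ at $\e=0$.
\end{proof}

\subsection{The case of the Grassmannian}
Before the general construction we describe the model $X=G(2,r)$, $r\ge6$, for which $\d=4$. A general point $p\in\s$ is a nondegenerate bivector on a four-dimensional subspace $A\subset\bC^r$. Then
$$
\Sigma=G(2,A)\,,\qquad \Pi_p=\Lambda^2A\,,\qquad M_p=A\ot(\bC^r/A)\,,
$$
and $\iota$ sends a plane to its orthogonal for the symplectic form dual to $p$. Let $\cU$ be the tautological subbundle on $G(2,A)$. The image of $\cT_1$ in $M$ is $\cU\ot(\bC^r/A)$, and $A/\cU\simeq\iota^*\cU(1)$. This gives \eqref{introseq} with $m=2(r-4)$.

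\subsection{The general case}
Let $\cN_i$ be the image of $\cT_i\to M$. Then $\cN_2=\iota^*\cN_1$.

\begin{proposition}\label{seqprop}
The rank of $M$ is an even number $2m$, with $1\le m\le n-\d$. The sheaves $\cN_1$ and $\cN_2$ are subbundles of $M$ of rank $m$, and on $\cS^\circ$ there is an exact sequence
\begin{equation}\label{mainseq}
0\ \to\ \cN_1\ \to\ M\ \to\ \cN_2(E)\ \to\ 0\,.
\end{equation}
\end{proposition}

\begin{proof}
First consider a point of $\cS^\circ\setminus E$, and write $p=x+y$ with $x,y\in\hat X$. The mixed second derivatives of $(x,y)\mapsto x+y$ vanish. Hence
\begin{equation}\label{orth}
Q_p(\cT_1,\cT_2) \ = \ 0\,.
\end{equation}
The images of $\cT_1$ and $\cT_2$ span $M_p$ by Lemma \ref{terracini}. By \eqref{orth}, a vector in both images is orthogonal to all of $M_p$, and so is zero. Thus $M_p$ is the direct sum of the two images. By symmetry the maps $\cT_i\to M$ have the same generic rank $m$, so $\trank M=2m$ and $m\ge1$. Both maps have rank at most $m$ everywhere, by semicontinuity. Therefore both have rank exactly $m$ on $\cS^\circ\setminus E$.

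Next we bound $m$. The kernel of $\cT_1\to M$ contains $\cT_1\cap\cT_2$, which has dimension $2(n+1)-\dim L_p=\d$. It also contains $x$. Indeed $Q_p(x,\cT_1)=0$ because $\hat X$ is a cone, and $Q_p(x,\cT_2)=0$ by \eqref{orth}. At a general point $x\notin\cT_2$, since $X$ is not linear. So the kernel has dimension at least $\d+1$, and $m\le n-\d$.

Now let $z\in E\cap\cS^\circ$, and let $\Sigma$ be the entry locus through $z$. The $(-1)$-eigenspace of $d\iota$ at $z$ is a line transverse to $E$. It is killed by $d\mu$, so it is tangent to $\Sigma$. Linearizing $\iota$ on $\Sigma$, we obtain a germ of a curve $z(\e)\subset\Sigma$, transverse to $E$, with $z(0)=z$ and $\iota z(\e)=z(-\e)$. Along this curve $M$ is a fixed vector space $M_p$. In a frame of $\cT_1$, the map $\cT_1\to M$ becomes a family of linear maps $\phi(\e):\bC^{n+1}\to M_p$. In the corresponding frame of $\cT_2=\iota^*\cT_1$, the map $\cT_2\to M$ is $\phi(-\e)$. Lemma \ref{terracini} gives
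$$
\tim\phi(0)+\tim\phi'(0) \ = \ M_p\,.
$$
Let $r=\trank\phi(0)\le m$. Since $\trank\phi(\e)\le m$ for all $\e$, the map $\ker\phi(0)\to\tcoker\phi(0)$ induced by $\phi'(0)$ has rank at most $m-r$. The image under $\phi'(0)$ of a complement of $\ker\phi(0)$ has dimension at most $r$. Hence
$$
2m \ \le \ r+(m-r)+r\,,
$$
and so $r=m$. Thus $\cT_1\to M$ has constant rank $m$ on all of $\cS^\circ$, and by symmetry so does $\cT_2\to M$.

Finally, Lemma \ref{terracini} gives a surjection $\cT_2(E)\to M/\cN_1$. It kills the kernel of $\cT_2(E)\to\cN_2(E)$ away from $E$, and therefore everywhere. The induced map $\cN_2(E)\to M/\cN_1$ is a surjection between bundles of rank $m$, so it is an isomorphism.
\end{proof}

\section{The $K$-theory of the entry loci}\label{Ksect}

\subsection{Integrality}
Fix an entry locus $\Sigma$, and set $u=e^h-1\in H^*(\Sigma)$. In this section $\equiv$ denotes equality modulo classes of cohomological degree greater than $2s$, where $s=\lfloor(\d-1)/2\rfloor$.

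\begin{proposition}\label{integralprop}
For every vector bundle $\cE$ on $\cS^\circ$ there are \emph{integers} $a_0,\ldots,a_s$ such that
$$
\tch(\cE|_\Sigma) \ \equiv \ a_0+a_1u+\cdots+a_su^s\,.
$$
\end{proposition}

\begin{proof}
Coherent sheaves extend from $\cS^\circ$ to $\cS$, and $\cS$ is smooth. So $K(\cS)\to K(\cS^\circ)$ is surjective. The classes in $K(\cS)$ whose Chern character on $\Sigma$ has the stated form make up a subring $R$. We must show that $R=K(\cS)$.

We claim that $K(\cS)$ is generated as a ring by the pull-back of $K(X\times X)$ and the line bundles $\cO(\pm E)$ and $\mu^*\cO(\pm1)$. By the projective bundle theorem, $K(\cS)$ is generated over $K(\cH)$ by $\mu^*\cO(\pm1)$. For the blow-up $\cH$ there is the localization sequence
$$
K(E)\ \to\ K(\cH)\ \to\ K(\cH\setminus E)\ \to\ 0\,,
$$
and $K(X\times X)$ surjects onto the last term. As $E\subset\cH$ is a projective bundle over $X$, the group $K(E)$ is generated by the classes $\pi_1^*\eta\cdot[\cO_E(iE)]$ with $\eta\in K(X)$ and $i\in\bZ$. The push-forward of such a class to $\cH$ is $\pi_1^*\eta\cdot\big([\cO(iE)]-[\cO((i-1)E)]\big)$. This proves the claim.

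The bundles $\mu^*\cO(\pm1)$ are trivial on $\Sigma$. By Lemma \ref{linelemma}, the bundles $\cO(\pm E)$ have Chern characters $(1+u)^{\pm1}$ on $\Sigma$. So these four line bundles lie in $R$.

It remains to consider $\xi\in K(X\times X)$. By Lemma \ref{BLlemma} and the K\"unneth formula, $\tch\xi\equiv P(H_1,H_2)$ for a polynomial $P$ with rational coefficients. By Lemma \ref{linelemma},
$$
\tch(\xi|_\Sigma) \ \equiv \ P(h,h)\,.
$$
Now pull $\xi$ back by the continuous map $(j,j):\bP^s\to X\times X$ of Lemma \ref{BLlemma}. If $t$ is the hyperplane class of $\bP^s$, we see that $P(t,t)$ is the Chern character of a class in the topological $K$-theory of $\bP^s$. That ring is generated by $\cO(1)$. So $P(t,t)$ is congruent modulo $t^{s+1}$ to a polynomial in $e^t-1$ with integer coefficients. Substituting $h$ for $t$ shows that $\xi\in R$.
\end{proof}

\subsection{Proof of Theorem \ref{mainthm}}
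By Proposition \ref{seqprop}, only the divisibility remains to be proved. Apply Proposition \ref{integralprop} to $\cN_1$:
$$
\tch(\cN_1|_\Sigma) \ \equiv \ a_0+a_1u+\cdots+a_su^s\,,\qquad a_i\in\bZ\,,\quad a_0=m\,.
$$
Since $\cN_2=\iota^*\cN_1$ and $\iota^*u=u$, the same formula holds for $\cN_2$. Restrict \eqref{mainseq} to $\Sigma$, where $M$ is trivial and $\tch\cO(E)=1+u$. This gives
$$
(2+u)\,(a_0+a_1u+\cdots+a_su^s) \ \equiv \ 2m\,.
$$
The class $h$ is ample and $s\le\dim\Sigma$, so $1,u,\ldots,u^s$ are linearly independent modulo degrees greater than $2s$. Therefore $2a_i+a_{i-1}=0$ for $1\le i\le s$, and
$$
m \ = \ a_0 \ = \ (-2)^s\,a_s\,.
$$
Thus $2^s$ divides $m$. As $1\le m\le n-\d$ and $s\ge(\d-2)/2$, the bound on $\d$ follows. \hfill\qed

\section{LQEL manifolds}\label{lqelsect}

\subsection{Lines through a general point}
We use the following theorem of Russo.

\begin{theorem}[{\cite[Theorem 2.3]{Ru}}]\label{russothm}
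Let $X$ be an LQEL manifold with $\d\ge3$, and let $x\in X$ be general. The Hilbert scheme $Y\subset\bP T_xX$ of lines in $X$ through $x$ is a smooth irreducible variety of dimension $(n+\d)/2-2$. It is an LQEL manifold of secant defect $\d-2$, and $\s(Y)=\bP T_xX$.
\end{theorem}

Assume now that $\d\ge5$ and that $X$ is not a quadric, so that $n>\d$. Write $T=T_xX$ and $N=N_xX$, and set
$$
k \ = \ (n-\d)/2 \ \ge \ 1\,,\qquad d \ = \ \d-2\,.
$$
Then $Y$ has dimension $k+d$, secant defect $d$, and codimension $k+1$ in $\bP T$. Fix a general point $u\in\hat Y$. Let $T'=\hat T_uY/\bC u$, and let
$$
\II':S^2T'\ \to\ T/\hat T_uY
$$
be the second fundamental form of $Y$ at $u$. Let $Z\subset\bP T'=\bP^{k+d-1}$ be the Hilbert scheme of lines in $Y$ through $[u]$. Theorem \ref{russothm}, applied to $Y$, shows that $Z$ is smooth and irreducible with secant defect $\d-4$.

The next lemma is the reason for passing from $X$ to $Y$. It obtains linear fibers from linear syzygies, a device that goes back to \cite{HKS,Ver}.

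\begin{lemma}\label{syzlemma}
The $k+1$ quadrics of $\II'$ cut out $Z$ as a scheme. They define a dominant rational map $\bP T'\dashrightarrow\bP^k$, and the closure of its general fiber is a linear space.
\end{lemma}

\begin{proof}
Let $B\subset\bP T$ be the scheme cut out by $\II$. It contains $Y$, so $\hat T_uY\subset\ker\II_u$ and $\trank\II_u\le k+1$. Because $\s(Y)=\bP T$, a general $v\in T$ is a sum $u+u'$ of two general points of $\hat Y$. The images of $\II_u$ and $\II_{u'}$ both contain $\II(u,u')=\tfrac12\II(v,v)\ne0$. By Proposition \ref{FHprop},
$$
2k+1 \ = \ \trank\II_v \ \le \ 2\trank\II_u-1\,.
$$
Hence $\trank\II_u=k+1$ and $\ker\II_u=\hat T_uY$. In particular $B=Y$ near $[u]$, and $\II_u$ identifies $T/\hat T_uY$ with $N':=\II_u(T)$.

Given $w\in\hat T_uY$, choose a curve $u+\e w+\e^2w_2+\e^3w_3+\cdots$ in $\hat Y$. Since $\II$ vanishes on this curve,
\begin{equation}\label{expand}
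\II(w,w)+2\,\II(u,w_2) \ = \ 0\,,\qquad \II(w,w_2)+\II(u,w_3) \ = \ 0\,.
\end{equation}
By definition, $\II'(w,w)$ is the class of $2w_2$. So the first equation says that $\II'$ is identified with the restriction of $-\II$ to $\hat T_uY$. It follows that the base scheme of $\II'$ is given by $\II(u,w)=\II(w,w)=0$. This is the scheme of lines in $B$ through $[u]$. A family of lines through $[u]$ lies in $B$ if and only if it lies in $Y$, because the two schemes agree near $[u]$. Thus the base scheme is $Z$. The map is dominant by Proposition \ref{FHprop} applied to $Y$, which gives $\trank\II'_w=k+1$ for general $w$.

Polarizing the first equation of \eqref{expand} gives $\II(\hat T_uY,\hat T_uY)\subset N'$. So for $w\in T'$ there is a well defined map
$$
A(w):T/\hat T_uY\ \to\ N/N'\,,\qquad t\ \mapsto\ \II(w,t)\,,
$$
which is linear in $w$. The second equation of \eqref{expand} reads
$$
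A(w)\,\II'(w,w) \ = \ 0\,.
$$
By Proposition \ref{FHprop}, $\tau(Y)=\s(Y)=\bP T$. So a general $w\in\hat T_uY$ is a general vector of $T$, and
$$
\trank A(w) \ \ge \ \trank\II_w-\dim N' \ = \ k\,.
$$
Therefore, for general $w$, the kernel of $A(w)$ is exactly the line spanned by $\II'(w,w)$. The fiber over a general point $[y]\in\bP^k$ is then contained in the linear space $\bP\{w\mid A(w)y=0\}$, and contains a dense open subset of it.
\end{proof}

\subsection{A Chern class calculation}
Intersection numbers on the blow-up of a smooth base locus are a standard tool for Cremona transformations, see \cite{ES}. We use the second Chern character on a pencil of fibers.

\begin{proposition}\label{chernprop}
Let $k\ge1$ and $d\ge3$. Let $Z\subset\bP^{k+d-1}$ be a smooth irreducible variety with $H^2(Z)=\bQ H$, cut out as a scheme by $k+1$ quadrics. Suppose that these quadrics define a dominant rational map to $\bP^k$, and that the closure of its general fiber is a linear space. Then $k=4$.
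\end{proposition}

\begin{proof}
Let $W\subset\bP^{k+d-1}\times\bP^k$ be the closure of the graph. It is the blow-up of $Z$. Let $D$ be the exceptional divisor and $\varphi:W\to\bP^k$ the second projection, and let $H$ and $g$ be the pull-backs of the two hyperplane classes. Then
$$
D \ = \ 2H-g\,.
$$
Let $c$ be the codimension of $Z$, and write $c_1(N_Z)=\nu H$. We compute the Chern character of $T_W$ in two ways.

First, with $i:D\to W$ the inclusion, there is the exact sequence \cite[Lemma 15.4]{Ful}
$$
0\ \to\ T_W\ \to\ T_{\bP^{k+d-1}}\ \to\ i_*\big(N_Z/\cO_D(D)\big)\ \to\ 0\,,
$$
in which pull-backs are understood. By Riemann--Roch, $\tch i_*N_Z=cD+(\nu HD-\frac c2D^2)+\cdots$ and $\tch i_*\cO_D(D)=e^D-1$. Hence
\begin{equation}\label{chblow}
\begin{aligned}
\tch_1T_W \ &= \ (k+d)\,H-(c-1)\,D\,,\\
\tch_2T_W \ &= \ \tfrac{k+d}2\,H^2-\nu\,HD+\tfrac{c+1}2\,D^2\,.
\end{aligned}
\end{equation}

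Second, let $\ell\subset\bP^k$ be a general line and $P=\varphi^{-1}(\ell)$. By Bertini's theorem $P$ is smooth of dimension $d$, with normal bundle $\cO(g)^{k-1}$. Since $W$ is irreducible, the fibers of $\varphi$ of dimension greater than $d-1$ lie over a set of codimension at least two, which $\ell$ avoids. So $P\to\ell$ is a flat family of subschemes of $\bP^{k+d-1}$. Its general member is a linear space, and therefore every member is. Thus $P=\bP\cF$ for a subbundle $\cF\subset\cO_\ell^{\,k+d}$ of rank $d$, say of degree $-\lambda$. On $P$ we have $g^2=0$, and the relative Euler sequence gives
\begin{equation}\label{chscroll}
\tch(T_W|_P) \ = \ (d-\lambda g)\,e^H+2g+(k-1)(1+g)\,.
\end{equation}

Because $P$ is a $\bP^{d-1}$-bundle over a line and $d\ge3$, the classes $H,g$ are linearly independent in $H^2(P)$, and the classes $H^2,Hg$ are linearly independent in $H^4(P)$. Comparing \eqref{chblow} and \eqref{chscroll} in degree one,
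$$
(k+d)H-(c-1)(2H-g) \ = \ dH+(k+1-\lambda)g\,.
$$
So $k=2(c-1)$ and $\lambda=c$. In degree two,
$$
\tfrac{k+d}2\,H^2-\nu\,(2H^2-Hg)+2(c+1)(H^2-Hg) \ = \ \tfrac d2\,H^2-c\,Hg\,.
$$
The coefficient of $H^2$ gives $2\nu=3c+1$, and the coefficient of $Hg$ gives $\nu=c+2$. Therefore $c=3$ and $k=4$.
\end{proof}

\noindent{\it Remark.} The values $c=3$, $\nu=5$, $k=4$ are those of $G(2,5)\subset\bP^9$ and its five Pl\"ucker quadrics. The coefficient of $H^2$ is visible on a single fiber and only determines the index of $Z$. The restriction on $k$ comes from the coefficient of $Hg$.

\subsection{Proof of Theorem \ref{lqelthm}}
Let $X$ be an LQEL manifold with $\d\ge7$ that is not a quadric. Then $Z$ has secant defect $\d-4\ge3$, so $H^2(Z)=\bQ H$ by Lemma \ref{BLlemma}. By Lemma \ref{syzlemma} and Proposition \ref{chernprop} we have $k=4$. That is,
\begin{equation}\label{eight}
n-\d \ = \ 8\,.
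\end{equation}
Suppose that $\d\ge9$. Then $Y$ is also an LQEL manifold of defect at least $7$, and $\dim Y-\d(Y)=k=4$. This contradicts \eqref{eight} for $Y$. So $\d$ is $7$ or $8$. \hfill\qed

\section{Remaining proofs}\label{restsect}

\noindent{\it Proof of Corollary \ref{lncor}.}
Suppose that $X$ is not linearly normal and that $n\ge a$. Then $X$ is an isomorphic projection of a nondegenerate $X'\subset\bP^{n+a+1}$, from a point that does not lie on $\s(X')$. So $\s(X')$ has dimension at most $n+a$, and $\d(X')\ge n-a+1\ge1$. Theorem \ref{mainthm} gives
$$
n-a+1 \ \le \ \d(X') \ \le \ 2\log_2(n-\d(X'))+2 \ \le \ 2\log_2(a-1)+2\,,
$$
contrary to the hypothesis on $n$. \hfill\qed

\medskip

\noindent{\it Proof of Corollary \ref{IIcor}.}
We may assume that $\II_v$ is neither injective nor surjective. By Proposition \ref{FHprop}, $\s(X)=\tau(X)$ has dimension $n+\trank\II_v<\dim\bP V$, and $\dim\ker\II_v=\d-1$. Now apply Theorem \ref{mainthm}. \hfill\qed

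\medskip

\noindent{\it Proof of Corollary \ref{singcor}.}
We may assume $\d\ge b+2$. Since $\s(X)\ne\bP V$, Palatini's lemma (see \cite{Zak}) gives $\dim\s(X)\ge n+2$. Hence $n\ge\d+1\ge b+3$. Let $\Lambda$ be a general linear space of codimension $b+1$. Then $X'=X\cap\Lambda$ is smooth, irreducible and nondegenerate in $\Lambda$, and $\s(X')\subset\s(X)\cap\Lambda\ne\Lambda$. Counting dimensions gives $\d(X')\ge\d-b-1\ge1$. Apply Theorem \ref{mainthm} to $X'$. \hfill\qed

\medskip

\noindent{\it Proof of Corollary \ref{eightcor}.}
If $m=n-\d$, then $X$ is an LQEL manifold. This is Scorza's lemma \cite[\S3.3]{Rubook}, and we recall the reason. The linear space $\bP\Pi_p$ has dimension $\dim\s(X)-2m=\d+1$. By the proof of Proposition \ref{seqprop} it contains $\pi_1(\Sigma)$, which is therefore a hypersurface in $\bP\Pi_p$. This hypersurface passes through both points of a general pair $(x,y)\in\Sigma$. By the trisecant lemma the line through $x$ and $y$ meets $X$ in a scheme of length two, so the hypersurface is a quadric.

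As $\s(X)\ne\bP V$, the variety $X$ is not itself a quadric. So $\d\le8$ by Theorem \ref{lqelthm}. If $\d>8$ we must therefore have $m\le n-\d-1$, and the second assertion follows from Theorem \ref{mainthm}. \hfill\qed

\end{document}
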